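\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\iip}[2]{\left(#1,#2\right)}
\newcommand{\der}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\aabs}[1]{\left\| #1 \right\|}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[The null X-ray transform without conjugate points]{The null X-ray transform on pseudo-Riemannian manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

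\begin{document}

\begin{abstract}
We prove that integrals over null geodesics determine a compactly supported smooth function on every non-trapping, pseudoconvex manifold of signature $(n_1,n_2)$, $n_1,n_2\geq2$, whose null geodesics have no conjugate points.
The metric is only assumed smooth, and no curvature bound, product structure or convex foliation is needed.
In dimension five and higher we also find the kernel on tensor fields of every order, with an arbitrary connection as attenuation.
We obtain a support theorem, uniqueness for the potential in an ultrahyperbolic equation, uniqueness for the non-abelian transform, and deformation rigidity of conformal structures.
A Pestov identity on the bundle of null frames shows that solutions of the transport equation are analytic in the direction variable, and a Carleman estimate then shows that they are polynomial.
\end{abstract}

\maketitle

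\section{Introduction}

Is a function on a pseudo-Riemannian manifold determined by its integrals along null geodesics?
For the corresponding Riemannian question the basic theorem is Mukhometov's: the answer is yes on every simple manifold~\cite{M}.
We prove the counterpart of that theorem for null geodesics, whenever the signature $(n_1,n_2)$ satisfies $n_1,n_2\geq2$.
The paper has three parts:
\begin{itemize}
\item
A unique continuation theorem for the transport equation near a single null vector, valid for every smooth metric (section~\ref{sec:local}).
\item
Injectivity and a support theorem on manifolds whose null geodesics have no conjugate points (section~\ref{sec:global}).
\item
Manifolds with boundary, and applications to potentials, connections and conformal structures (section~\ref{sec:applications}).
\end{itemize}

Throughout, $(M,g)$ is a smooth connected pseudo-Riemannian manifold of signature $(n_1,n_2)$ with $n_1,n_2\geq2$, and $n=n_1+n_2$.
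We call a manifold without boundary \emph{null simple} if the following hold:
\begin{enumerate}
\item[(i)] No maximal null geodesic is contained in a compact set.
\item[(ii)] For every compact $K\subset M$ there is a compact $K'\supset K$ containing all null geodesic segments with endpoints in~$K$.
\item[(iii)] There are no conjugate points along null geodesics.
\end{enumerate}
Conditions (i) and (ii) are the usual non-trapping and pseudoconvexity conditions of Duistermaat and H\"ormander~\cite{DH}.
All three conditions depend only on the conformal class of~$g$.
Examples are the interior of a pseudo-Riemannian product of two simple manifolds, a ball in~$\R^{n_1,n_2}$ with any metric $C^2$-close to the flat one, and a small coordinate ball in an arbitrary manifold.

The signature enters through totally null planes, that is, planes on which~$g$ vanishes identically.
They exist exactly when $n_1,n_2\geq2$, and our results say nothing about the Lorentzian case.

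\subsection{Methods and results}

Our main result is theorem~\ref{thm:main}.
It says that the null X-ray transform is injective on compactly supported smooth functions on every null simple manifold.
If $n\geq5$, it also says that a symmetric tensor field of any order is in the kernel if and only if it is the sum of a potential field and a multiple of~$g$.
Both statements allow attenuation by any connection, unitary or not.

Theorem~\ref{thm:support} is a support theorem for partial data.
Suppose that a function integrates to zero over a connected open family of null geodesics without conjugate points.
If one member of the family misses the support of the function, then all of them do.

Both results rest on theorem~\ref{thm:local}.
It concerns a solution $u(x,v)$ of the transport equation which is defined near one null vector and vanishes on one side of a hypersurface.
The hypersurface has to be convex only in the direction of that vector, and the conclusion is that~$u$ is a polynomial in~$v$.

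The proof of theorem~\ref{thm:local} has two main steps.
First we differentiate~$u$ repeatedly along totally null planes.
These derivatives satisfy a Pestov identity on the bundle of null frames, for an arbitrary metric, and the identity shows that~$u$ is analytic in~$v$.
Then we collect the derivatives into a generating function.
It solves an equation of Schr\"odinger type, and a Carleman estimate forces it to vanish.

To pass to global results we remove layers from the space of null geodesics instead of the manifold.
The contact structure of that space and the absence of conjugate points take the place of a convex foliation.

Corollary~\ref{cor:boundary} extends the main theorem to tensor fields smooth up to a boundary.
Corollary~\ref{cor:calderon} recovers the potential in an ultrahyperbolic equation from Cauchy data.
Corollary~\ref{cor:connection} recovers a connection from parallel transport along null geodesics.
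Corollary~\ref{cor:deformation} shows that a deformation of the metric which preserves the exit points of null geodesics is trivial.

One case remains open.
In signature $(2,2)$ we treat functions but not tensor fields of positive order.
Theorem~\ref{thm:local} is false for one-forms in that signature, as we show in section~\ref{sec:remarks}.

\subsection{Related results}

The problem was introduced by Ilmavirta~\cite{I}.
He proved injectivity for functions and one-forms on conformal products of two non-positively curved Riemannian manifolds, treated flat spaces and tori, and asked whether general pseudo-Riemannian manifolds have a useful Pestov identity; see also~\cite[Section~3.4.2]{IM}.
Agrawal and Stefanov~\cite{AS} studied the flat transform further.
Oksanen, Salo, Stefanov and Uhlmann~\cite{OSSU} reduced inverse boundary value problems for operators of real principal type to transforms of this kind and left their injectivity open.

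The strongest published results that we know of beyond products are due to Mazzucchelli, Salo and Tzou~\cite{MST}.
For real-analytic metrics they proved local uniqueness for functions near a null geodesic without conjugate points, and injectivity in the presence of a pseudoconvex foliation.
Their results extend Stefanov's Lorentzian ones~\cite{S} and use analytic microlocal analysis.
Theorem~\ref{thm:local} removes the analyticity assumption when $n_1,n_2\geq2$.
For smooth stationary Lorentzian metrics see~\cite{FIO}.

In Riemannian geometry, Pestov identities solve the tensor problem in non-positive curvature~\cite{PS} and on simple surfaces~\cite{PSU}.
The method of Uhlmann and Vasy~\cite{UV} handles tensors and connections in dimension three and higher under a convex foliation condition~\cite{SUV,PSUZ}.
Boman's example~\cite{B} shows that support theorems fail for general smooth weights.
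Our proof therefore has to use the polynomial dependence of the transport equation on the direction.

Several ideas below have predecessors.
Repeated differentiation in the direction variable underlies Strichartz's proof of the Euclidean support theorem~\cite{Str}.
Our chain of equations~\eqref{eq:chain} is a parabolic version of the one of Guillemin and Kazhdan~\cite{GK}.
Null planes and complex directions are basic to twistor methods~\cite{LM,BP}.
Lemma~\ref{lma:mixed} is a weighted form of the classical principle that bounds for pure derivatives give joint analyticity~\cite{Br}.
The weighted estimates use H\"ormander's commutator method~\cite[Chapter~28]{H}.

\section{Unique continuation for the null transport equation}
\label{sec:local}

Let
\begin{equation}
N=\{(x,v)\in TM;\ v\neq0,\ g(v,v)=0\},
\end{equation}
and let~$X$ be the geodesic vector field on~$N$.
Neighborhoods in~$N$ are taken to be conic.
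Functions take values in a finite-dimensional Euclidean space~$E$; complex vector spaces are regarded as real ones.
We fix a smooth one-form~$A$ with values in $\operatorname{End}(E)$.

An $m$-tensor field is a smooth function on~$TM$ which is a homogeneous polynomial of degree~$m$ on each fiber.
Tensor fields of negative order are zero.
On tensor fields~$X$ acts as the symmetrized covariant derivative~$\nabla^s$.

Each cone~$N_x$ is a connected analytic manifold, and the quadratic form~$g_x$ is irreducible and indefinite.
Hence a polynomial which vanishes on a non-empty open subset of~$N_x$ vanishes on all of~$N_x$ and is divisible by~$g_x$.
We use this fact freely.

Let~$u$ be positively homogeneous of degree $m-1$ in~$v$.
We say that~$u$ is \emph{polynomial at} a point of~$N$ if it agrees with an $(m-1)$-tensor field in a neighborhood of that point.
For $m=0$ this means that~$u$ vanishes near the point.

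\begin{theorem}
\label{thm:local}
Assume $m=0$ or $n\geq5$.
Let $(x_0,v_0)\in N$, and let~$r$ be a smooth real function near~$x_0$ such that at~$x_0$
\begin{equation}
\label{eq:r}
r=0,\qquad
\der r(v_0)=0,\qquad
\der r|_{v_0^\perp}\neq0,\qquad
\nabla^2r(v_0,v_0)<0.
\end{equation}
Let~$u$ be smooth near $(x_0,v_0)$ in~$N$ and positively homogeneous of degree $m-1$.
Suppose that $u=0$ where $r<0$, and that
\begin{equation}
\label{eq:transport}
(X+A)u=f
\end{equation}
for an $m$-tensor field~$f$.
Then~$u$ is polynomial at $(x_0,v_0)$.
\end{theorem}

In sections~\ref{sec:fields}--\ref{sec:local-proof} the functions $u$, $f$ and~$r$ are as in the theorem.

\subsection{Vector fields and commutators}
\label{sec:fields}

Put $d=n-2$.
Choose a null vector~$\ell$ at~$x_0$ with $g(v_0,\ell)=1$.
The space $\{v_0,\ell\}^\perp$ has the indefinite signature $(n_1-1,n_2-1)$, so it has a basis $w_1,\dots,w_d$ of null vectors.
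By~\eqref{eq:r} we may assume $\der r(w_1)\neq0$.
Let $Q_{ij}=g(w_i,w_j)$, so that $Q_{ii}=0$.

Call this frame~$p_0$.
Let~$P$ be the bundle of all frames
\begin{equation}
p=(x;v,w_1,\dots,w_d,\ell)
\end{equation}
with the same inner products as~$p_0$.
It is a principal $O(n_1,n_2)$-bundle.
We pull functions back from~$N$ to~$P$ and work in a fixed small neighborhood of~$p_0$.

Let~$X$ and~$H_i$ be the horizontal lifts of~$v$ and~$w_i$ with respect to the Levi-Civita connection.
Let~$V_i$ be the fundamental vector field of the infinitesimal change of frame
\begin{equation}
v\mapsto w_i,\qquad w_j\mapsto-Q_{ij}\ell,\qquad\ell\mapsto0.
\end{equation}
Its flow takes $(v,w_i)$ to $(v+sw_i,w_i)$.
The structure equations give
\begin{equation}
\label{eq:commutators}
[V_i,V_j]=0,\qquad[V_i,X]=H_i,\qquad[V_i,H_i]=0.
\end{equation}
The last formula holds because $Q_{ii}=0$.

The field $Y_i=[X,H_i]$ is vertical.
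Up to sign it acts on the frame by the curvature endomorphism of the pair $(v,w_i)$, so it is polynomial on each fiber.

We integrate with respect to the measure defined by the canonical parallelism of~$P$.
By the structure equations the standard horizontal fields and the fundamental fields are divergence free, and hence so is~$Y_i$.
We write $\aabs{\cdot}$ and $\iip{\cdot}{\cdot}$ for $L^2$ norms and inner products.

When the index~$i$ is fixed, we drop it and write $u_k=V^ku/k!$.
Since $V^{m+1}f=0$, applying~$V^{k+1}$ to~\eqref{eq:transport} gives
\begin{equation}
\label{eq:chain}
(X+A(v))u_{k+1}+(H+A(w))u_k=0,\qquad k\geq m.
\end{equation}

We also need a bound for the curvature term.
A fundamental field~$D$ moves~$v$ in a direction orthogonal to~$v$.
By homogeneity,~$Du$ is therefore a linear combination of $u,V_1u,\dots,V_du$ with constant coefficients.
Moreover $(\operatorname{ad}V)^3D=0$, because~$V$ has degree one in the grading of the Lie algebra by degrees $-1,0,1$ defined by~$v$ and~$\ell$.
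Writing~$Y$ in terms of fundamental fields and commuting them past~$V^k$, we get
\begin{equation}
\label{eq:Y-bound}
\abs{YV^ku}
\leq
C\sum_{l=0}^2k^l\Big(\abs{V^{k-l}u}+\sum_{j=1}^d\abs{V^{k-l}V_ju}\Big)
\end{equation}
for $k\geq2$, with~$C$ independent of~$k$.

\subsection{A Pestov identity and analyticity in the direction}

Take coordinates $(t,\xi)$ on~$P$, centered at~$p_0$, in which $X=\partial_t$.
By~\eqref{eq:r} we have $r\leq C\abs{\xi}-ct^2$, so $t^2\leq C\abs{\xi}$ on $\supp u$.
We use the weight
\begin{equation}
a=(\eps_0^2-\abs{\xi}^2)_+\,e^{\Lambda t^2},\qquad\alpha=\log a.
\end{equation}
The constant $\Lambda\geq1$ will be chosen later.
Given~$\Lambda$, we take~$\eps_0$ so small that $\supp a\cap\supp u$ is compact in the chart and
\begin{equation}
\label{eq:convexity}
X^2\alpha-(X\alpha)^2=2\Lambda-4\Lambda^2t^2\geq\Lambda
\end{equation}
on that set.

We write $\alpha_X=X\alpha$, and similarly for other fields.
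The function $\alpha_X=2\Lambda t$ is smooth.
In general a derivative of~$\alpha$ is $O(a^{-j})$, where~$j$ is the number of differentiations in directions other than~$X$.

In this subsection~$k$ is large.
All weighted functions then vanish to high order where $a=0$, which justifies the integrations by parts.
Constants are independent of~$k$.
They may depend on~$\Lambda$ and~$\eps_0$ unless we say otherwise.

Equation~\eqref{eq:chain} involves only the pure derivatives~$V_i^ku$, while~\eqref{eq:Y-bound} contains mixed ones.
The first lemma compares the two.
For $\beta\in\N^d$ with $\abs{\beta}=k$ put
\begin{equation}
\omega_\beta=\exp\Big(\frac1k\sum_i\beta_i^2-k\Big),
\qquad
\nu_\beta=\aabs{a^{k-1/2}V_1^{\beta_1}\cdots V_d^{\beta_d}u},
\end{equation}
and let $M_k=\max_{\abs{\beta}=k}\omega_\beta\nu_\beta$.
With $e_1,\dots,e_d$ the standard basis, we have
\begin{equation}
\label{eq:omega}
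\omega_{ke_i}=1,\qquad\omega_{(k-1)e_i+e_j}\geq e^{-2},\qquad\omega_\beta\geq e^{-k}.
\end{equation}

\begin{lemma}
\label{lma:mixed}
For large~$k$ we have $M_k\leq\max_i\nu_{ke_i}+CkM_{k-1}$.
\end{lemma}

\begin{proof}
We may suppose that the maximum~$M_k$ is attained at some~$\beta$ with $\beta_i,\beta_j\geq1$ and $i\neq j$.
In this proof inner products and adjoints are taken with the weight~$a^{2k-1}$.
Then $V_j^*=-V_j-(2k-1)V_j\alpha$, so all commutators $[V_i,V_j^*]$ are functions of size $O(ka^{-2})$.
For any indices $i,j$ we have
\begin{equation}
\label{eq:mixed-parts}
\aabs{V_iV_jF}^2
=
\iip{V_j^*V_jF}{V_i^*V_iF}-\iip{[V_i,V_j^*]V_jF}{V_iF}.
\end{equation}

Let~$F$ be the derivative of~$u$ of multi-index $\beta-e_i-e_j$.
Put $\beta^\pm=\beta\pm(e_i-e_j)$ and $\lambda=\omega_{\beta^+}/\omega_{\beta^-}\in[e^{-4},e^4]$.
We use~\eqref{eq:mixed-parts} for the pairs $(i,j)$, $(i,i)$ and $(j,j)$ to get
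\begin{equation}
\nu_\beta^2
\leq
\tfrac12\big(\lambda\nu_{\beta^+}^2+\lambda^{-1}\nu_{\beta^-}^2\big)
+Ck\big(\nu_{\beta-e_i}^2+\nu_{\beta-e_j}^2\big).
\end{equation}
The first term is at most $M_k^2/(\omega_{\beta^+}\omega_{\beta^-})$, and $\omega_{\beta^+}\omega_{\beta^-}=e^{4/k}\omega_\beta^2$.
Since $\log\omega_\beta$ is a Lipschitz function of~$\beta$, multiplication by~$\omega_\beta^2$ gives
\begin{equation}
M_k^2\leq e^{-4/k}M_k^2+CkM_{k-1}^2.
\end{equation}
Thus $M_k\leq CkM_{k-1}$.
\end{proof}

Now fix~$i$ and drop it from the notation.
Let $\kappa=k+\frac12$ and $S_0=\frac12(XV+VX)$, so that $XV+(k+1)H=S_0+\kappa H$.
Conjugation gives
\begin{equation}
\label{eq:conjugated}
a^\kappa(S_0+\kappa H)a^{-\kappa}=S+\kappa T,
\end{equation}
where
\begin{equation}
\begin{aligned}
S&=S_0+\kappa^2q,& q&=\alpha_X\alpha_V-\alpha_H,\\
T&=T_0-(S_0\alpha),& T_0&=H-\alpha_XV-\alpha_VX.
\end{aligned}
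\end{equation}
The operator~$S$ is symmetric and~$T$ is antisymmetric.
The following is our Pestov identity.

\begin{lemma}
\label{lma:pestov}
The function $W=a^\kappa u_k$ satisfies
\begin{equation}
\begin{split}
\aabs{(S+\kappa T)W}^2
&=
\aabs{SW}^2+\kappa^2\aabs{TW}^2-\kappa^3\iip{(T_0q)W}{W}
\\&\quad
-\kappa\iip{VW}{[X,T]W}-\kappa\iip{XW}{[V,T]W},
\end{split}
\end{equation}
where
\begin{equation}
\label{eq:T-commutators}
\begin{split}
[X,T]&=Y-(X\alpha_X)V+\alpha_XH-(X\alpha_V)X-(XS_0\alpha),\\
[V,T]&=-(V\alpha_X)V-(V\alpha_V)X-\alpha_VH-(VS_0\alpha).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts gives
\begin{equation}
2\iip{S_0W}{TW}=-\iip{VW}{XTW}-\iip{XW}{VTW}.
\end{equation}
Since~$T$ is antisymmetric, we have $\iip{VW}{TXW}+\iip{XW}{TVW}=0$ and $2\iip{qW}{TW}=-\iip{(T_0q)W}{W}$.
Expanding the square gives the identity, and~\eqref{eq:T-commutators} follows from~\eqref{eq:commutators}.
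\end{proof}

\begin{lemma}
\label{lma:analytic}
Near $(x_0,v_0)$ the function~$u$ extends to a smooth function on the bundle of complex null vectors over~$M$, and the extension is holomorphic in~$v$.
\end{lemma}

\begin{proof}
Define
\begin{equation}
b_k=\frac{M_k}{(k-1)!},
\qquad
c_k=\max_i\frac{\aabs{a^{k-1/2}XV_i^ku}}{k!},
\end{equation}
and $s_k=c_k+b_k+b_{k-1}+b_{k-2}$.
These numbers are finite because~$u$ is smooth.
We will show that $s_{k+1}\leq Cs_k$ for large~$k$.

Fix~$i$, let $W=a^\kappa u_k$, and put $\mathcal E=(\abs{XW}+k\abs{W})/a$.
Since~$\alpha_X$ is bounded, $\aabs{\mathcal E}\leq Cs_k$.
We have the pointwise relations
\begin{equation}
\label{eq:pointwise}
\begin{split}
a^\kappa Zu_k&=ZW+O(\mathcal E)\qquad\text{for }Z=V,H,Y,\\
HW&=TW+\alpha_XVW+O(\mathcal E).
\end{split}
\end{equation}
With the bounds for the derivatives of~$\alpha$, formulas~\eqref{eq:T-commutators} become
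\begin{equation}
\begin{split}
[X,T]W&=YW-(X^2\alpha-\alpha_X^2)VW+O(\abs{TW}+\mathcal E),\\
[V,T]W&=O\big((\abs{VW}+\abs{TW}+\mathcal E)/a\big).
\end{split}
\end{equation}
Also $T_0q=O(a^{-2})$.
By~\eqref{eq:chain} and~\eqref{eq:conjugated},
\begin{equation}
(S+\kappa T)W=-a^\kappa\big(A(v)Vu_k+(k+1)A(w)u_k\big)=O(\abs{VW}+\mathcal E).
\end{equation}
We insert these in lemma~\ref{lma:pestov}, divide by~$\kappa$ and use~\eqref{eq:convexity}.
The result is
\begin{equation}
\label{eq:pestov-estimate}
\begin{split}
\kappa\aabs{TW}^2+\Lambda\aabs{VW}^2
&\leq
\aabs{YW}\aabs{VW}+C\aabs{VW}\aabs{TW}+C\kappa^{-1}\aabs{VW}^2
\\&\quad
+Cs_k\big(\aabs{VW}+\aabs{TW}+s_k\big).
\end{split}
\end{equation}

By~\eqref{eq:Y-bound}, \eqref{eq:omega} and~\eqref{eq:pointwise},
\begin{equation}
\aabs{YW}\leq C_0b_{k+1}+Cs_k.
\end{equation}
The first term comes only from the derivatives~$V^kV_ju$ in~\eqref{eq:Y-bound}, which carry exactly the weight~$a^\kappa$ in the definition of~$M_{k+1}$.
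Therefore~$C_0$ is independent of~$\Lambda$ and~$\eps_0$.
For~$k$ large, depending on~$\Lambda$ and~$\eps_0$, estimate~\eqref{eq:pestov-estimate} now gives
\begin{equation}
\label{eq:TV}
\aabs{TW}+\aabs{VW}\leq\frac{C_1}{\Lambda}b_{k+1}+Cs_k,
\end{equation}
where $C_1\geq1$ is also independent of~$\Lambda$ and~$\eps_0$.

Choose $\Lambda=2C_1$.
Estimate~\eqref{eq:TV} holds for every~$i$.
Together with lemma~\ref{lma:mixed} and~\eqref{eq:pointwise} it gives $b_{k+1}\leq\frac12b_{k+1}+Cs_k$.
Hence $b_{k+1}$, $\aabs{TW}$ and $\aabs{VW}$ are all $O(s_k)$.
By~\eqref{eq:pointwise} so is $\aabs{a^\kappa Hu_k}$, and then by~\eqref{eq:chain} so is~$c_{k+1}$.
This proves $s_{k+1}\leq Cs_k$.
On a neighborhood of~$p_0$ where~$a$ is bounded below, we conclude that
\begin{equation}
\label{eq:L2-analytic}
\aabs{V_1^{\beta_1}\cdots V_d^{\beta_d}u}\leq C^{\abs{\beta}+1}\abs{\beta}!
\qquad\text{for all }\beta.
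\end{equation}

It remains to recover smoothness in~$x$.
Fix a frame field~$p(x)$ with $p(x_0)=p_0$.
Let~$h$ range over the subgroup of frame changes that preserve the ray of~$v$.
Flowing from $p(x)h$ for unit time along $\sum z_iV_i$ gives coordinates $(x,h,z)$ near~$p_0$ in which $V_i=\partial_{z_i}$.

By Fubini's theorem,~\eqref{eq:L2-analytic} holds in $L^2(\der x\,\der z)$ for some fixed~$h$, with a larger~$C$.
For this~$h$ the variables $(x,z)$ are coordinates on $N/\R_+$, and~$u$ is an analytic function of~$z$ with values in $L^2(\der x)$.
Expand it in Chebyshev polynomials on a small cube centered at $z=0$.
The coefficient with multi-index~$\beta$ is $O(e^{-c\abs{\beta}})$ in $L^2(\der x)$.
It is bounded in every~$H^{2j}$, uniformly in~$\beta$, because~$u$ is smooth.
By interpolation it is $O(e^{-c\abs{\beta}/2})$ in every~$H^j$.
The series therefore converges with all derivatives for~$z$ in a fixed complex neighborhood of~$0$.
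Homogeneity completes the proof.
\end{proof}

\subsection{A Carleman estimate}

From now on $i=1$, so $Hr(p_0)\neq0$.
The functions~$u_k$ are the Taylor coefficients of $s\mapsto u(x,v+sw)$.
We form the generating function
\begin{equation}
U(p,\theta)=\sum_{j=0}^\infty u_{m+j}(p)\frac{(\mathrm i\theta)^j}{j!},
\end{equation}
with values in $E\otimes\C$.
By lemma~\ref{lma:analytic} and Cauchy's estimates it is entire in~$\theta$, and there is $R>0$ such that~$U$ and each of its derivatives are $O(e^{R\abs{\theta}})$.
This holds for complex frames near~$p_0$ as well, and~$U$ is holomorphic in the frame at each fixed~$x$.

We write $\partial=\partial_\theta$.
The chain~\eqref{eq:chain} says that $LU=0$, where
\begin{equation}
L=(X+A(v))\partial+\mathrm i(H+A(w)).
\end{equation}
Our aim is to improve the exponential bound for~$U$ to square integrability in~$\theta$.

Let $\abs{p-p_0}^2$ be the sum of the squared differences of the coordinates of~$x$ and of the frame vectors, in a chart of~$M$.
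Put $\rho=r+c\abs{p-p_0}^2$ with $c>0$ small.
At~$p_0$ we then have $X\rho=0$, $H\rho\neq0$ and $X^2\rho<0$.
For small $\eps>0$ the set
\begin{equation}
\mathcal K=\supp u\cap\{\rho\leq3\eps\}
\end{equation}
is compact and lies within distance $O(\sqrt\eps)$ of~$p_0$.
On~$\mathcal K$ we thus have
\begin{equation}
\label{eq:rho}
\abs{X\rho}\leq C\sqrt\eps,\qquad\abs{H\rho}\geq c,\qquad X^2\rho\leq-c,
\end{equation}
and the variable $y=\rho/\eps-1$ lies in $[-1,2]$.

Let $0<\delta_0<1$, $b=2\delta_0^{-8}$ and $\sigma=\theta+b$, where $\theta\geq0$.
Choose a smooth function $\delta=\delta(\sigma)\in[\delta_0,1]$ which equals~$\delta_0$ for $\sigma\leq2b$, equals~$1$ for large~$\sigma$, and satisfies
\begin{equation}
\abs{(\sigma\partial)^j\log\delta}\leq\eta,\qquad j=1,2.
\end{equation}
Here~$\eta$ is a small absolute constant.
With $\jy=\sqrt{y^2+\delta^2}$, our weight is
\begin{equation}
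\Phi=\sigma\psi,\qquad\psi=81(R+2)(y+\jy)^4.
\end{equation}
For $-1\leq y\leq2$ it has the following elementary properties:
\begin{enumerate}
\item[(a)] $\psi\geq(R+2)\delta^8$, and hence $\Phi\geq4$.
\item[(b)] $\psi\geq R+2$ if $y\geq1$ or if~$\sigma$ is so large that $\delta=1$.
\item[(c)] $\Phi\leq324(R+2)$ if $y\leq-\frac12$ and $\theta\leq b$.
\end{enumerate}

In the rest of this subsection the constants $c$ and~$C$ are independent of~$\eps$, $\delta_0$ and~$\theta$.
Constants~$C_\eps$ may depend on~$\eps$ but not on~$\delta_0$ or~$\theta$.

Regard $\lambda=\log\Phi$ as a function of $(\rho,\sigma)$.
The operators $\partial_y$ and $\delta\partial_\delta$ take $\log(y+\jy)$ to $1/\jy$ and $1-y/\jy$, respectively.
It follows that
\begin{equation}
\label{eq:lambda}
\begin{gathered}
\mu\coloneqq\lambda_\rho=\frac4{\eps\jy}\geq\frac1\eps,
\qquad
\abs{\lambda_{\rho\rho}}\leq\frac{\mu^2}4,
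\qquad
\sigma\lambda_{\rho\sigma}=O(\eta\mu),
\\
\sigma\lambda_\sigma=1+O(\eta),
\qquad
\sigma^2\lambda_{\sigma\sigma}=-1+O(\eta).
\end{gathered}
\end{equation}
Since also $\psi\leq C\jy^4$, we have for $0\leq j,l\leq2$
\begin{equation}
\label{eq:Phi-bounds}
\abs{\partial_\rho^j\partial_\sigma^l\Phi}\leq C\Phi\mu^j\sigma^{-l},
\qquad
\psi\mu^j\leq C\eps^{-j}.
\end{equation}

\begin{lemma}
\label{lma:carleman}
Let~$\eta$ and~$\eps$ be small enough, independently of~$\delta_0$.
Let~$W$ be smooth and supported in $\mathcal K\times(0,\infty)$, and let it decay exponentially with its derivatives as $\theta\to\infty$.
Then
\begin{equation}
\eps^{-2}\int\sigma\psi\abs{W}^2
\leq
C\aabs{e^{-\Phi}L(e^\Phi W)}^2+C\eps^2\int\sigma^{-1}\psi\abs{YW}^2.
\end{equation}
\end{lemma}

\begin{proof}
We have $e^{-\Phi}(X\partial+\mathrm iH)e^\Phi=\mathcal S+\mathcal T$, where
\begin{equation}
\begin{split}
\mathcal S&=X\partial+\mathrm iH+\Phi_X\Phi_\sigma,\\
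\mathcal T&=\Phi_\sigma X+\Phi_X\partial+\Phi_{X\sigma}+\mathrm i\Phi_H.
\end{split}
\end{equation}
The operator~$\mathcal S$ is symmetric and~$\mathcal T$ is antisymmetric.
Computing $[\mathcal S,\mathcal T]$ and integrating by parts, we get
\begin{equation}
\label{eq:carleman-identity}
\begin{split}
\aabs{(\mathcal S+\mathcal T)W}^2
&=
\aabs{\mathcal SW}^2+\aabs{\mathcal TW}^2-\int\mathcal Q
\\&\quad
+\int\mathcal R\abs{W}^2-\re\int\Phi_\sigma\ip{\mathrm iYW}{W}.
\end{split}
\end{equation}
Here $\mathcal R=\Phi_{XX\sigma\sigma}-(\Phi_\sigma X+\Phi_X\partial)(\Phi_X\Phi_\sigma)$ and
\begin{equation}
\begin{split}
\mathcal Q
&=
\Phi_{XX}\abs{\partial W}^2+(XH\Phi+HX\Phi)\re\ip{\partial W}{\mathrm iW}+\Phi_{HH}\abs{W}^2
\\&\quad
+2\re\ip{\Phi_{X\sigma}\partial W+\mathrm i\Phi_{H\sigma}W}{XW}+\Phi_{\sigma\sigma}\abs{XW}^2.
\end{split}
\end{equation}

Put
\begin{equation}
Z=(X\rho)\partial W+\mathrm i(H\rho)W,
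\qquad
\Theta=\Phi_\rho Z+\Phi_\sigma XW,
\end{equation}
so that $\mathcal TW=\Theta+\Phi_{X\sigma}W$.
The chain rule gives $\mathcal Q=\abs{\Theta}^2/\Phi+\Phi\mathcal Q_1+\Phi\mu\mathcal Q_2$ with
\begin{equation}
\begin{split}
\mathcal Q_1&=\lambda_{\rho\rho}\abs{Z}^2+2\lambda_{\rho\sigma}\re\ip{Z}{XW}+\lambda_{\sigma\sigma}\abs{XW}^2,\\
\mathcal Q_2&=(X^2\rho)\abs{\partial W}^2+(XH\rho+HX\rho)\re\ip{\partial W}{\mathrm iW}+(H^2\rho)\abs{W}^2.
\end{split}
\end{equation}
Since $\Theta/\Phi=\mu Z+\lambda_\sigma XW$, we have $\abs{\lambda_\sigma XW}^2\geq\frac12\mu^2\abs{Z}^2-\abs{\Theta/\Phi}^2$.
For small~$\eta$ it follows from~\eqref{eq:lambda} that
\begin{equation}
\begin{split}
-\mathcal Q_1
&\geq(1-C\eta)\abs{\lambda_\sigma XW}^2-(\tfrac14+C\eta)\mu^2\abs{Z}^2
\\&\geq\tfrac18\mu^2\abs{Z}^2-\abs{\Theta/\Phi}^2.
\end{split}
\end{equation}
From~\eqref{eq:rho} we get
\begin{equation}
-\mathcal Q_2\geq c\abs{\partial W}^2-C\abs{W}^2,
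\qquad
\abs{W}^2\leq C\abs{Z}^2+C\eps\abs{\partial W}^2.
\end{equation}
As $\mu\geq1/\eps$, these combine for small~$\eps$ to
\begin{equation}
\label{eq:Q-positive}
-\mathcal Q\geq c\,\Phi\mu\big(\abs{\partial W}^2+\eps^{-1}\abs{W}^2\big)-\frac{2\abs{\Theta}^2}{\Phi}.
\end{equation}

By (a) we have $2\abs{\Theta}^2/\Phi\leq\abs{\mathcal TW}^2+\Phi_{X\sigma}^2\abs{W}^2$.
By~\eqref{eq:rho} and~\eqref{eq:Phi-bounds} we have $\abs{X^j\partial^l\Phi}\leq C\Phi(\mu\sqrt\eps)^j\sigma^{-l}$ for $j,l\leq2$, and so
\begin{equation}
\abs{\mathcal R}+\Phi_{X\sigma}^2\leq C\Phi\psi^2\mu^2\eps\leq C\Phi\mu.
\end{equation}
The terms of $e^{-\Phi}L(e^\Phi W)$ that contain~$A$ are $O(\abs{\partial W}+\abs{W})$, while $\Phi\mu\geq4/\eps$.
For small~$\eps$ all these errors are absorbed by the positive term in~\eqref{eq:Q-positive}.
Thus~\eqref{eq:carleman-identity} gives
\begin{equation}
\eps^{-2}\int\sigma\psi\abs{W}^2
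\leq
C\aabs{e^{-\Phi}L(e^\Phi W)}^2+C\int\psi\abs{YW}\abs{W},
\end{equation}
and the claim follows from Cauchy's inequality.
\end{proof}

The curvature term in lemma~\ref{lma:carleman} cannot be absorbed for a general~$W$.
We will use
\begin{equation}
\label{eq:W}
W=e^{-\Phi}\chi(y)\chi_0(\theta)U,
\end{equation}
where $\chi$ and~$\chi_0$ are fixed smooth functions with values in $[0,1]$.
We take $\chi=1$ for $y\leq1$, $\chi=0$ for $y\geq2$, $\chi_0=0$ for $\theta\leq\frac12$, and $\chi_0=1$ for $\theta\geq1$.
For this~$W$ the analyticity of~$U$ along the fibers gives an inequality of Bernstein type.

\begin{lemma}
\label{lma:bernstein}
For every fixed $\theta\geq0$ the function~\eqref{eq:W} satisfies
\begin{equation}
\int_P\psi\abs{YW}^2\leq C\eps^{-2}\sigma^2\int_P\psi\abs{W}^2+C_\eps e^{-\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
We may ignore the constant factor~$\chi_0(\theta)$.
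Let $J=\lceil\sigma\rceil$.
Take an Ehrenpreis cutoff~$\chi_J$ which equals~$1$ for $y\leq1$, vanishes for $y\geq2$, and satisfies $\lvert\chi_J^{(l)}\rvert\leq(CJ)^l$ for $l\leq J$; see~\cite[Theorem~1.4.2]{H}.
Put $F=\chi_J(y)U$.
We claim that
\begin{equation}
\label{eq:top-derivative}
\abs{Y^JF}\leq(CJ/\eps)^J.
\end{equation}
To compute~$Y^JF$ at a point, we may replace~$\chi_J$ by its Taylor polynomial of degree~$J$ there.
The field~$Y$ and the functions~$\rho$ and~$U$ are holomorphic on the complexified fibers.
Along the flow of~$Y$ for complex times of modulus at most~$c\eps$, the variable~$y$ changes by at most~$1$.
The modified function is then bounded by $Ce^{CJ+R\theta}$, and Cauchy's estimate gives~\eqref{eq:top-derivative}.

Let $\phi=\Phi-\frac12\log\psi$ and $\nu_j=\aabs{e^{-\phi}Y^jF}_{L^2(P)}$.
We have $\mu^2\leq16\eps^{-2}\delta_0^{-2}\leq C\sigma\eps^{-2}$.
With~\eqref{eq:lambda} and~\eqref{eq:Phi-bounds} this gives
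\begin{equation}
\abs{Y\Phi}\leq C\sigma\eps^{-1},\qquad\abs{Y^2\phi}\leq C\sigma\eps^{-2}.
\end{equation}
The adjoint of~$Y$ for the weight~$e^{-2\phi}$ is $Y^*=-Y+2Y\phi$, and $[Y,Y^*]=2Y^2\phi$.
Hence
\begin{equation}
\nu_j^4
\leq\nu_{j-1}^2\aabs{e^{-\phi}Y^*Y^jF}^2
\leq\nu_{j-1}^2\big(\nu_{j+1}^2+C\sigma\eps^{-2}\nu_j^2\big).
\end{equation}
So the ratio $\nu_j^2/\nu_{j-1}^2$ decreases by at most $C\sigma\eps^{-2}$ when~$j$ grows by one.

Let~$C_2$ be a large constant and suppose $\nu_1>2C_2\sigma\eps^{-1}\nu_0$.
Then $\nu_j\geq C_2\sigma\eps^{-1}\nu_{j-1}$ for all $j\leq J$.
Since~$e^{-\phi}$ is bounded,~\eqref{eq:top-derivative} gives
\begin{equation}
\nu_1\leq\Big(\frac{\eps}{C_2\sigma}\Big)^{J-1}\Big(\frac{CJ}\eps\Big)^J\leq C_\eps e^{-\sigma}.
\end{equation}
In all cases, therefore, $\nu_1\leq2C_2\sigma\eps^{-1}\nu_0+C_\eps e^{-\sigma}$.

Where $y\leq1$ we have $W=e^{-\Phi}F$ and $YW=e^{-\Phi}YF-(Y\Phi)W$.
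Where $y\geq1$, both $e^{-\Phi}F$ and~$YW$ are bounded by $C_\eps e^{-\sigma}$, by~(b).
The lemma follows.
\end{proof}

\begin{lemma}
\label{lma:L2}
There is a neighborhood~$\Omega$ of~$p_0$ such that $U\in L^2(\Omega\times\R)$.
\end{lemma}

\begin{proof}
By (b) the function~\eqref{eq:W} decays exponentially, so lemma~\ref{lma:carleman} applies.
By lemma~\ref{lma:bernstein} the curvature term is at most $C\int\sigma\psi\abs{W}^2+C_\eps$.
We fix~$\eps$ so small that the first part is absorbed in the left-hand side.

Since $LU=0$, the function $L(\chi\chi_0U)$ is supported where $y\geq1$ or $\theta\leq1$, and it is bounded by $C_\eps e^{R\theta}$.
By (a) and (b), we have $\aabs{e^{-\Phi}L(e^\Phi W)}\leq C_\eps$.
Hence $\int\Phi\abs{W}^2\leq C_\eps$.

Let~$\Omega$ be a small neighborhood of~$p_0$ on which $\rho<\eps/2$.
By (a) and (c),
\begin{equation}
\int_1^b\int_\Omega\abs{U}^2\leq C_\eps.
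\end{equation}
The constant does not depend on~$\delta_0$, and $b\to\infty$ as $\delta_0\to0$.
Negative~$\theta$ are covered by the symmetry $U(p,-\theta)=\overline{U(p,\theta)}$.
\end{proof}

\subsection{Proof of theorem~\ref{thm:local}}
\label{sec:local-proof}

By lemma~\ref{lma:L2} and the Paley--Wiener theorem,
\begin{equation}
U(p,\theta)=\int_{-R}^Re^{\mathrm is\theta}\hat U(p,s)\,\der s
\end{equation}
for some $\hat U\in L^2(\Omega\times\R)$ supported in $\abs{s}\leq R$.
The equation $LU=0$ becomes
\begin{equation}
\big(H+sX+A(w+sv)\big)\hat U=0.
\end{equation}
Since $Xr(p_0)=0$ and $Hr(p_0)\neq0$, the field $H+sX$ is transversal to $\{r=0\}$ near $\{p_0\}\times[-R,R]$.
The function~$\hat U$ vanishes where $r<0$.
By uniqueness for ordinary differential equations it vanishes near that whole segment.
Thus $u_m=U(\,\cdot\,,0)$ vanishes near~$p_0$.
This proves the theorem for $m=0$.

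Now let $m\geq1$ and $n\geq5$.
Fix a frame field $(v,w_1,\dots,w_d,\ell)$ through~$p_0$ and put
\begin{equation}
v(z)=v+\sum z_iw_i-\tfrac12Q(z,z)\ell,
\qquad
\tilde u(x,z)=u(x,v(z)).
\end{equation}
If $Q(e,e)=0$, then
\begin{equation}
\label{eq:null-line}
v(z+se)=v(z)+s\,w(z,e),
\qquad
w(z,e)=\sum e_iw_i-Q(z,e)\ell.
\end{equation}
For real $(z,e)$ near $(0,(1,0,\dots,0))$ and~$x$ near~$x_0$, the vectors $v(z)$ and $w(z,e)$ are the first two vectors of a frame near~$p_0$.
Therefore $(e\cdot\partial_z)^m\tilde u=0$ for these $x$, $z$ and~$e$.

This expression is a polynomial in~$e$, and~$Q$ is irreducible because $d\geq3$.
So it vanishes for all complex null vectors~$e$ of~$Q$.
These include the coordinate vectors, so $\tilde u(x,\cdot\,)$ is a polynomial.
Its restriction to every complex null line has degree at most $m-1$.

Write $\tilde u(x,z)=F(v(z))$, where~$F$ is a homogeneous polynomial on $T_xM$ of the least possible degree $j\geq m-1$.
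Suppose $j>m-1$.
The coefficient of~$s^j$ on the line~\eqref{eq:null-line} is $F(w(z,e))$, and it must vanish.
The vectors $w(z,e)$ are dense in the complex null cone of the hyperplane~$\ell^\perp$.
Hence $F|_{\ell^\perp}$ is divisible by $g|_{\ell^\perp}$, which means that $F=g(\ell,\cdot\,)F_1+gF_2$.
Since $g(\ell,v(z))=1$, we get $\tilde u=F_1(v(z))$, contrary to the choice of~$j$.

Thus $j=m-1$.
Modulo~$g$, the polynomial~$F$ depends linearly on finitely many values of $\tilde u(x,\cdot\,)$, so it can be chosen smoothly in~$x$.
By homogeneity $u=F$ near $(x_0,v_0)$.
\qed

\subsection{Remarks}
\label{sec:remarks}

The assumption $n\geq5$ was used only for the irreducibility of~$Q$.
In signature $(2,2)$ there are two families of null planes, and the hypersurface can be tangent to a plane of one of them.
The theorem then fails for one-forms.

To see this, write the points of~$\R^{2,2}$ as $(a,b)\in\R^2\times\R^2$, with $g=\det(\der a,\der b)$.
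Consider the null vectors $(-se,e)$ with $e\in\R^2\setminus0$ and $s>1$.
Let $\phi\in C^\infty(\R^2\times\R)$ be positive in the open unit ball and zero elsewhere, and put
\begin{equation}
u=\int\frac{\phi(a+\tau b,\tau)}{\tau-s}\,\der\tau.
\end{equation}
Then $Xu=\int e\cdot\nabla_a\phi(a+\tau b,\tau)\,\der\tau$ is a one-form.
Let $r=1-\min_\tau(\abs{a+\tau b}^2+\tau^2)$.
Conditions~\eqref{eq:r} hold at $a=(1,0)$, $b=0$, $e=(0,1)$, $s=2$, and $u=0$ where $r<0$.
But $\partial_su>0$ wherever $r>0$, so~$u$ is not a function of the base point alone.

This example is local.
We do not know whether theorem~\ref{thm:main} below holds for $m\geq1$ in signature $(2,2)$.

\section{The X-ray transform on null simple manifolds}
\label{sec:global}

Let~$M$ have no boundary and satisfy conditions (i) and (ii) of the introduction.
Let~$G$ be the set of oriented, unparametrized, maximal null geodesics.
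The null geodesic flow defines a flow on the bundle $LM=N/\R_+$, whose fibers $S^{n_1-1}\times S^{n_2-1}$ are compact and connected.

By~\cite[Theorem~6.4.2]{DH}, conditions (i) and (ii) imply that~$G$ is a smooth manifold and that~$LM$ is diffeomorphic to an open subset of $G\times\R$ in which the orbits are the vertical intervals.
In particular~$G$ is connected, and both ends of a null geodesic leave every compact set for good.
We write $\pi\colon N\to G$ for the projection.

For a compactly supported $m$-tensor field~$f$ and an affinely parametrized null geodesic~$\gamma$, the attenuated null X-ray transform is
\begin{equation}
I_Af(\gamma)=\int\mathcal P(t)^{-1}f(\gamma(t),\dot\gamma(t))\,\der t.
\end{equation}
Here~$\mathcal P$ is an invertible solution of $\dot{\mathcal P}+A(\dot\gamma)\mathcal P=0$.
The vanishing of $I_Af(\gamma)$ does not depend on the choice of~$\mathcal P$ or of the parameter.
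For $A=0$ this is the usual integral.

\begin{theorem}
\label{thm:main}
Let $(M,g)$ be null simple, of signature $(n_1,n_2)$ with $n_1,n_2\geq2$, and let~$A$ be any smooth $\operatorname{End}(E)$-valued one-form.
\begin{enumerate}
\item
If $f\in C_0^\infty(M;E)$ and $I_Af=0$, then $f=0$.
\item
Let $n_1+n_2\geq5$ and $m\geq1$.
A compactly supported $m$-tensor field~$f$ satisfies $I_Af=0$ if and only if
\begin{equation}
\label{eq:gauge}
f=(\nabla^s+A)h+gk
\end{equation}
for compactly supported tensor fields~$h$ and~$k$ of orders $m-1$ and $m-2$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{thm:support}
Let $(M,g)$ satisfy (i) and (ii), with $n_1,n_2\geq2$.
Let $\mathcal G\subset G$ be a connected open set of null geodesics without conjugate points.
Suppose that $f\in C_0^\infty(M;E)$ and $I_Af=0$ on~$\mathcal G$.
If one geodesic in~$\mathcal G$ misses $\supp f$, then every geodesic in~$\mathcal G$ does.
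\end{theorem}

\subsection{The space of null geodesics}

The tangent space~$T_\gamma G$ consists of the Jacobi fields~$J$ along~$\gamma$ with $g(J,\dot\gamma)$ constant, modulo~$\dot\gamma$ and~$t\dot\gamma$.
The hyperplanes
\begin{equation}
\mathcal C_\gamma=\{J;\ g(J,\dot\gamma)=0\}
\end{equation}
have dimension $2n-4$ and form a contact structure on~$G$; see~\cite{KT}.

The null geodesics through~$\gamma(t)$ form an immersed submanifold of~$G$.
Its tangent space at~$\gamma$ is the subspace $\mathcal V_t\subset\mathcal C_\gamma$ of dimension $n-2$ defined by $J(t)\in\R\dot\gamma(t)$.
An element of $\mathcal V_t\cap\mathcal V_{t'}$ has a representative which vanishes at both~$t$ and~$t'$.
If~$\gamma$ has no conjugate points, it follows that
\begin{equation}
\label{eq:skies}
\mathcal C_\gamma=\mathcal V_t\oplus\mathcal V_{t'}\qquad\text{for }t\neq t'.
\end{equation}

\begin{lemma}
\label{lma:normal}
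Let $\mathcal G\subset G$ be open and connected, and let $B\subset\mathcal G$ be a relatively closed set with $\emptyset\neq B\neq\mathcal G$.
Then there are $\gamma\in B$ and a smooth function~$\phi$ near~$\gamma$ such that $\phi(\gamma)=0$, $\phi\leq0$ on~$B$, and $\der\phi|_{\mathcal C_\gamma}\neq0$.
\end{lemma}

\begin{proof}
Bony's theorem~\cite{Bo} states that a closed set~$B$ is invariant under the flow of a smooth vector field~$Z$ if $\der\phi(Z)=0$ whenever the restriction of a smooth function~$\phi$ to~$B$ has a local maximum.
If the lemma failed,~$B$ would thus be invariant under all vector fields tangent to~$\mathcal C$.
A contact structure is bracket generating, so the Chow--Rashevskii theorem would give $B=\mathcal G$.
\end{proof}

\subsection{Proofs of theorems~\ref{thm:main} and~\ref{thm:support}}

Let~$f$ be a compactly supported $m$-tensor field, let $K=\supp f$, and let~$K'$ be as in~(ii).
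Let~$u$ be the solution of $(X+A)u=f$ on~$N$ which vanishes near the initial end of every null geodesic.
It is smooth and positively homogeneous of degree $m-1$.
If $I_Af(\gamma)=0$, then~$u$ vanishes near the other end of~$\gamma$ as well, and hence at all points of~$\gamma$ outside~$K'$.

\begin{lemma}
\label{lma:continuation}
Assume $m=0$ or $n\geq5$.
Let $\mathcal G\subset G$ be a connected open set of null geodesics without conjugate points.
Suppose that $I_Af=0$ on~$\mathcal G$ and that one geodesic in~$\mathcal G$ misses~$K$.
Then~$u$ is polynomial at every point of~$\pi^{-1}\mathcal G$.
\end{lemma}

\begin{proof}
Let $\Sigma\subset\pi^{-1}\mathcal G$ be the set of points at which~$u$ is not polynomial, and let $B=\pi(\Sigma)$.
The set~$\Sigma$ is relatively closed and lies over the compact set~$K'$, so~$B$ is closed in~$\mathcal G$.
The geodesics missing~$K$ form an open set on which $u=0$, so $B\neq\mathcal G$.

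Suppose $B\neq\emptyset$, and take~$\gamma$ and~$\phi$ from lemma~\ref{lma:normal}.
We pull~$\phi$ back to~$LM$ near the lift~$q(t)$ of~$\gamma$.
Then $X\phi=0$, and~$u$ is polynomial at every point where $\phi>0$.
We write~$z$ for local coordinates on the fibers of~$LM$.
Call~$t$ \emph{exceptional} if $\partial_z\phi(q(t))=0$, that is, if $\der\phi|_{\mathcal V_t}=0$.
By~\eqref{eq:skies} at most one value of~$t$ is exceptional.

\emph{Points that are not exceptional.}
Near such a point~$q(t)$ we can use~$\phi$ as one of the fiber coordinates.
In a product neighborhood the fibers of $\{\phi>0\}$ are then non-empty and connected.
So there is a tensor field~$h_t$ near~$\gamma(t)$ such that $u=h_t$ on $\{\phi>0\}$ near~$q(t)$.
It is unique as a function on~$N$, and $(X+A)h_t=f$ on~$N$.
By uniqueness, $h_{t'}=h_t$ near~$q(t')$ when~$t'$ is close to~$t$.

The difference $u-h_t$ solves the homogeneous transport equation near~$q(t)$.
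Therefore the set of~$t$ for which $u=h_t$ near~$q(t)$ is open and closed in any interval without exceptional values.
This set contains all~$t$ near both ends of~$\gamma$, where $u=0$.
Hence~$u$ is polynomial at~$q(t)$ whenever~$t$ is not exceptional.

Since $\gamma\in B$, there is an exceptional value, say $t=0$, and the point $(x_0,v_0)=(\gamma(0),\dot\gamma(0))$ lies in~$\Sigma$.

\emph{A hypersurface through~$x_0$.}
Subtract from~$\phi$ a large multiple of the squared distance to~$\gamma$ in a chart of~$G$.
This preserves the properties in lemma~\ref{lma:normal} and does not change $\der\phi(\gamma)$.
In a product neighborhood of~$q(0)$ we may then assume that $\partial_z^2\phi$ is negative definite, and that $\phi(x,\cdot\,)$ has its maximum at a smoothly varying point~$z(x)$.
Put
\begin{equation}
r(x)=-\phi(x,z(x)).
\end{equation}

We check~\eqref{eq:r}.
Clearly $r(x_0)=0$.
Since $\partial_z\phi(q(0))=0$, we have $\der\phi(J)=-\der r(J(0))$ for $J\in T_\gamma G$.
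Hence $\der r(v_0)=0$ and $\der r|_{v_0^\perp}\neq0$.
Let $v(x,z)$ be a null vector representing the point $(x,z)$.
Differentiating $X\phi=0$ in~$z$ gives $X\partial_z\phi=\der r(\partial_zv)\neq0$ at~$q(0)$.
Since $\phi(q(t))=0$, we get for small~$t$
\begin{equation}
-r(\gamma(t))\geq c\abs{\partial_z\phi(q(t))}^2\geq c't^2.
\end{equation}
Thus $\nabla^2r(v_0,v_0)<0$.

\emph{Removing the polynomial part.}
A homogeneous polynomial of degree $m-1$ is determined on~$N_x$ by its jet of a fixed finite order at any one point of~$N_x$.
Apply a smooth left inverse of this jet map to the jet of $u(x,\cdot\,)$ at~$z(x)$.
This gives an $(m-1)$-tensor field~$h$ in a full neighborhood of~$x_0$.

The fiber of $\{\phi>0\}$ over~$x$ is convex.
It is non-empty exactly when $r(x)<0$, and it then contains~$z(x)$.
Hence $u=h$ on $\{\phi>0\}$, and $(X+A)h=f$ on~$N$ over $\{r<0\}$.
For small $\tau>0$ it also follows that $h=h_{\pm\tau}$ near $q(\pm\tau)$, so $u=h$ near these two points.

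Now let $(x,v)$ be close to $(x_0,v_0)$, with $r(x)<0$.
Along the geodesic through $(x,v)$ the function~$r$ is concave for $\abs{t}\leq\tau$.
It therefore stays negative on $[0,\tau]$ or on $[-\tau,0]$.
On that interval $(X+A)(u-h)=0$, and $u-h$ vanishes at its far end.
So $u=h$ at $(x,v)$.

Theorem~\ref{thm:local} now applies to $u-h$ and shows that~$u$ is polynomial at $(x_0,v_0)$.
This contradiction proves that $B=\emptyset$.
\end{proof}

For $m=0$ the lemma gives $u=0$ on~$\pi^{-1}\mathcal G$.
Then $f=0$ on the open set swept out by the geodesics in~$\mathcal G$.
This proves theorem~\ref{thm:support}.

For theorem~\ref{thm:main} we need a null geodesic that misses~$K$.
By (i) the manifold is not compact, so there is a point $x\notin K'$.
Consider the directions in~$L_xM$ whose forward ray meets~$K$, and those whose backward ray does.
These two sets are closed, by the description of~$LM$ above.
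They are disjoint because $x\notin K'$, and $v\mapsto-v$ interchanges them.
Since~$L_xM$ is connected, they do not cover it.

Suppose $I_Af=0$.
Lemma~\ref{lma:continuation} applies with $\mathcal G=G$, so~$u$ is polynomial at every point of~$N$.
The cones~$N_x$ are connected, so~$u$ is the restriction to~$N$ of a single trace-free tensor field~$h$, which is supported in~$K'$.
The tensor field $f-(\nabla^s+A)h$ vanishes on~$N$ and is therefore divisible by~$g$.
This gives~\eqref{eq:gauge}, and for $m=0$ it gives $f=0$.
Conversely,~\eqref{eq:gauge} implies $I_Af=0$ by the fundamental theorem of calculus.
\qed

\section{Manifolds with boundary and applications}
\label{sec:applications}

In this section~$M$ is compact with smooth boundary, and~$r$ is a boundary defining function, positive in the interior.
We call~$M$ \emph{null simple with boundary} if the following hold:
\begin{itemize}
\item $\nabla^2r(v,v)<0$ for all non-zero null vectors~$v$ tangent to~$\partial M$.
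\item Every null geodesic reaches~$\partial M$ in finite time in both directions.
\item Null geodesics have no conjugate points.
\end{itemize}
The metric induced on the boundary is allowed to degenerate.

By the first condition,~$r$ has no local minimum along a null geodesic in a collar of the boundary.
Hence the interior of~$M$ is null simple.
As in Riemannian geometry, the three conditions are open by compactness.
They therefore persist on a slightly larger manifold $\{r\geq-\eps\}$, for any smooth extension of~$g$.

\begin{corollary}
\label{cor:boundary}
Let~$M$ be null simple with boundary, and let $m=0$ or $n\geq5$.
An $m$-tensor field~$f$, smooth up to the boundary, satisfies $I_Af=0$ if and only if~\eqref{eq:gauge} holds with~$h$ and~$k$ smooth on~$M$ and $h|_{\partial M}=0$.
In particular,~$I_A$ is injective on $C^\infty(M;E)$.
\end{corollary}

\begin{proof}
Only one direction needs proof, so let $I_Af=0$.
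We first reduce to the case where~$f$ vanishes to infinite order at~$\partial M$.

Suppose $f=r^jf_j$ with~$f_j$ smooth.
Any null vector~$v$ tangent to~$\partial M$ is a limit of tangent vectors of maximal null geodesics that shrink to a point.
Dividing~$I_Af$ by $\int r^j\,\der t$ along these geodesics, we get $f_j(v)=0$.

The restriction of~$g$ to~$T_x\partial M$ is indefinite.
It is therefore irreducible or a product of two distinct real linear forms, and in both cases it divides the restriction of~$f_j$.
Hence $f_j=\der r\,h_j+gk_j$ at~$\partial M$ for some smooth~$h_j$ and~$k_j$.
The field
\begin{equation}
f-(\nabla^s+A)\frac{r^{j+1}h_j}{j+1}-gr^jk_j
\end{equation}
is $O(r^{j+1})$ and is still in the kernel of~$I_A$.
Induction and Borel's lemma complete the reduction.

Now extend~$A$ smoothly and~$f$ by zero to $\{r>-\eps\}$.
A null geodesic that leaves~$M$ does not return, so the transform still vanishes and theorem~\ref{thm:main} applies.
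The field~$h$ in its proof equals~$u$ on~$N$, so it vanishes outside~$M$ and hence on~$\partial M$.
\end{proof}

\subsection{Potentials, connections and conformal structures}

Let~$\Box_g$ be the Laplace--Beltrami operator of~$g$, which is ultrahyperbolic.
For $q\in C^\infty(M)$ the Cauchy data set is
\begin{equation}
\mathcal D_q=\{(\phi|_{\partial M},\der\phi|_{\partial M});\ \phi\in H^2(M),\ (\Box_g+q)\phi=0\},
\end{equation}
where $\der\phi|_{\partial M}$ includes the transversal derivative.
A link between such operators and the null X-ray transform was anticipated in~\cite{I} and established in~\cite{OSSU}.

\begin{corollary}
\label{cor:calderon}
Let~$M$ be null simple with boundary, and let $q_1,q_2\in C^\infty(M)$ agree to infinite order at~$\partial M$.
If $\mathcal D_{q_1}=\mathcal D_{q_2}$, then $q_1=q_2$.
\end{corollary}

\begin{proof}
We use~\cite[Theorem~1.2]{OSSU}.
For a second order operator with real principal symbol and no trapped null bicharacteristics, it states that two potentials with the same boundary jets and the same Cauchy data have equal integrals over all maximal null bicharacteristics.
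Thus $I_0(q_1-q_2)=0$, and corollary~\ref{cor:boundary} applies.
\end{proof}

The remaining two applications concern nonlinear problems.

\begin{corollary}
\label{cor:connection}
Let~$M$ be null simple with boundary and $n\geq5$.
Let~$A_1$ and~$A_2$ be smooth one-forms with values in complex square matrices of the same size.
Suppose that the connections $\der+A_1$ and $\der+A_2$ have the same parallel transport along every maximal null geodesic.
Then
\begin{equation}
A_2=F^{-1}\der F+F^{-1}A_1F
\end{equation}
for a smooth invertible matrix function~$F$ on~$M$ with $F|_{\partial M}=\mathrm{Id}$.
\end{corollary}

\begin{proof}
We use the standard pseudolinearization, as in~\cite{PSUZ}.
Let~$F$ solve $XF+A_1F-FA_2=0$ on~$N$, with $F=\mathrm{Id}$ at the initial point of each null geodesic.
It is the quotient of the two parallel transports.
So it is invertible and equals~$\mathrm{Id}$ at the final point too.

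Define $A\colon Z\mapsto A_1Z-ZA_2$ on the space of matrices.
Then $(X+A)(F-\mathrm{Id})=A_2-A_1$, and so $I_A(A_2-A_1)=0$.
Corollary~\ref{cor:boundary} gives a matrix function~$h$ on~$M$ with $(\der+A)h=A_2-A_1$ and $h|_{\partial M}=0$.
By uniqueness along geodesics, $F=\mathrm{Id}+h$ is a function on~$M$, and $\der F+A_1F-FA_2=0$.
\end{proof}

\begin{corollary}
\label{cor:deformation}
Let $n\geq5$, and let $g_s$, $0\leq s\leq1$, be a smooth family of metrics which agree in a neighborhood of~$\partial M$ and make~$M$ null simple with boundary.
Suppose that for every inward pointing null vector at~$\partial M$ the exit point of the corresponding geodesic is independent of~$s$.
Then there are diffeomorphisms~$\Psi_s$ of~$M$, equal to the identity on~$\partial M$, such that $\Psi_s^*g_s$ is conformal to~$g_0$.
\end{corollary}

\begin{proof}
Parametrize the null geodesics~$\gamma_s$ with a given initial direction affinely by $[0,1]$.
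Their endpoints are fixed and their energy $\int_0^1g_s(\dot\gamma_s,\dot\gamma_s)\,\der t$ is zero.
Geodesics are critical points of the energy, so differentiation in~$s$ shows that $\partial_sg_s$ integrates to zero over all null geodesics of~$g_s$.

By theorem~\ref{thm:main}, we have
\begin{equation}
\partial_sg_s=\mathcal L_{Z_s}g_s+k_sg_s
\end{equation}
for a function~$k_s$ and a vector field~$Z_s$ which vanishes near~$\partial M$.
The one-form $2g_s(Z_s,\cdot\,)$ is the solution of the transport equation used in the proof of that theorem, so it depends smoothly on~$s$.
If~$\Psi_s$ is the flow of~$-Z_s$, then $\partial_s(\Psi_s^*g_s)=(k_s\circ\Psi_s)\Psi_s^*g_s$.
The claim follows by integration.
\end{proof}

\subsection{Remarks}

Corollary~\ref{cor:deformation} is about families of metrics.
We do not prove that two arbitrary null simple metrics with the same scattering data are conformally isometric.

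The Riemannian problem on a simple manifold~$M_0$ is a special case of the null problem.
The pseudo-Riemannian product of~$M_0$ and a flat torus~$\T^3$ is null simple with boundary, and its null geodesics project to the geodesics of~$M_0$.
Apply corollary~\ref{cor:boundary} to the pullback of a tensor field on~$M_0$ with vanishing X-ray transform.
The solution of the transport equation depends only on $(x,v)\in TM_0$.
It is also a polynomial in $(v,v')$ on the cone $\abs{v}=\abs{v'}$, where~$v'$ is the velocity on the torus.
Averaging over rotations of~$v'$ shows that it is a polynomial in~$v$, so the tensor field is potential.

\end{document}
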